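# Almost everywhere convergence of polynomials of best approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the trigonometric polynomials of best $L_p$ approximation of a real function $f\in L_p(\mathbb T)$, $1<p<\infty$, converge to $f$ almost everywhere. The corresponding nonlinear maximal operator has weak type $(p,p)$ and strong type $(r,r)$ for $p<r<\infty$. For $p=2$ this is the theorem of Carleson and Hunt. As applications, we obtain a maximal realization of the moduli of smoothness and almost everywhere convergence of the derivatives of best approximants. The convergence theorem fails for $p=1$.

## 1. Introduction

A best approximant is defined through a norm, and the definition says nothing about its values at individual points. It is therefore natural to ask whether best approximants recover a function, and its smoothness, pointwise.

Let $\mathcal T_n$ be the space of real trigonometric polynomials of degree at most $n$. For a real $f\in L_p(\mathbb T)$, $1<p<\infty$, let $P_n(f)\in\mathcal T_n$ be its best approximant in $L_p$, so that $\|f-P_n(f)\|_p=E_n(f)_p$. Kolomoitsev and Tikhonov [11] proved that

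$$
\Big(\sum_{j>n}2^{-jk\tau}\|P_{2^j}(f)^{(k)}\|_p^\tau\Big)^{1/\tau}\lesssim\omega_k(f,2^{-n})_p\lesssim\Big(\sum_{j>n}2^{-jk\theta}\|P_{2^j}(f)^{(k)}\|_p^\theta\Big)^{1/\theta},
$$

where $\omega_k$ is the modulus of smoothness, $\tau=\max(p,2)$ and $\theta=\min(p,2)$. They obtained the same inequalities for Fourier sums. Thus, in norm, the two processes behave alike.

Pointwise, much more is known about Fourier sums, which converge almost everywhere by the Carleson–Hunt theorem [4, 10]. The geometric method used for best approximants in [11] cannot give such a result, since it also applies to general orthogonal series, which may diverge.

For $p\ne2$, an argument going back to Jackson gives uniform convergence of $P_n(f)$ when $E_n(f)_\infty=o(n^{-1/p})$, see [8, §6.2]. Localization of the error of best $L_1$ approximation was studied in [12]. The closest result for general $f\in L_p$ is due to Andô and Amemiya [1]. They proved almost everywhere convergence of best $L_p$ approximants with respect to increasing $\sigma$-algebras, a nonlinear version of Doob's theorem. We know of no earlier result of this kind for polynomials.

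Our purpose is to prove the corresponding version of Carleson's theorem. Put $P^*f=\sup_n|P_n(f)|$. We show that for every $1<p<\infty$

$$
|\{P^*f>\lambda\}|\lesssim\lambda^{-p}\|f\|_p^p,\qquad \|P^*f\|_r\lesssim\|f\|_r\quad(p<r<\infty).\tag{1.1}
$$

Consequently,

$$
P_n(f)\to f\quad\text{almost everywhere for every real } f\in L_p(\mathbb T).\tag{1.2}
$$

It also follows that best $L_p$ approximants measure smoothness in every $L_r$, $p<r<\infty$, even with the supremum inside the norm:

$$
\Big\|\sup_{m\ge n}\big(|f-P_m(f)|+m^{-k}|P_m(f)^{(k)}|\big)\Big\|_r\asymp\omega_k(f,1/n)_r.\tag{1.3}
$$

The operator $P_n$ has no kernel. Its linearization is an orthogonal projection with the weight $|f-P_n(f)|^{p-2}$, which is degenerate and changes with $n$. We therefore do not use the linear Carleson theorem.

The paper is arranged as follows. In Section 2, we include $P_n(f)$ in a two-parameter family of extremal polynomials and prove a nonlinear inequality of Bernstein–Szegő type. It rests on the invariant measure of a Monge–Ampère foliation, a construction known from [2, 6, 14].

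Section 3 supplies a substitute for Bessel's inequality, based on weighted logarithmic capacity. Related ideas are Yamaguchi's subharmonicity of capacity [15] and the entropy function of Bessonov and Denisov [3].

In Section 4, we estimate all extremal polynomials of one degree simultaneously and compare neighbouring degrees. Section 5 contains the proofs of (1.1)–(1.3). The decomposition into levels used there goes back to Carleson [4], and is close to its recent linear form in Fragkos and Krause [7]. Section 6 treats $p=1$.

Throughout, $q=p/(p-1)$ and $\mathcal M$ is the Hardy–Littlewood maximal operator. Periodic sets are measured over one period. Unless stated otherwise, the positive constants $c,C$, including those in exponents, and the constants in $\lesssim$, $\asymp$ depend only on $p$. In (1.1) and (1.3) they may also depend on $r$ and $k$.

## 2. Extremal polynomials

### 2.1. Basic inequalities

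In Sections 2–4, we fix a real $f\in C^\infty(\mathbb T)$ and $\rho>0$, and put

$$
\varphi(t)=\tfrac1p(t^2+\rho^2)^{p/2},\qquad F=p\,\varphi(f),\qquad W(t)=\int_0^t\sqrt{\varphi''}.
$$

No constant will depend on $f$ or $\rho$.

For $z=x+iy$ in the upper half-plane $\mathbb H$, let $\langle h\rangle_z$ be the Poisson integral of $h$, and let $\|h\|_{p,z}=\langle|h|^p\rangle_z^{1/p}$. For polynomials $T,T'$, set

$$
g_T=\varphi'(T-f),\qquad J_z(T)=\langle\varphi(T-f)\rangle_z,\qquad A_T(z)=\langle Tg_T\rangle_z,
$$

$$
d_z(T,T')=\|W(T-f)-W(T'-f)\|_{2,z}.
$$

Convexity gives $Tg_T\ge\varphi(T-f)-\varphi(f)$. Hence

$$
A_T(z)\ge c\|T\|_{p,z}^p-C\langle F\rangle_z,\qquad\text{and clearly}\qquad\|g_T\|_{q,z}^q\lesssim\|T\|_{p,z}^p+\langle F\rangle_z.\tag{2.1}
$$

With $\ell=|a|+|b|+\rho$, we have $|W(a)-W(b)|\asymp|a-b|\ell^{p/2-1}$ and $|\varphi'(a)-\varphi'(b)|\asymp|a-b|\ell^{p-2}$. Therefore $|a-b|^p+|\varphi'(a)-\varphi'(b)|^q\lesssim|W(a)-W(b)|\ell^{p/2}$. The Cauchy–Schwarz inequality now yields

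$$
d_z(T,T')^2\le\langle(T-T')(g_T-g_{T'})\rangle_z,\tag{2.2}
$$

$$
\|T-T'\|_{p,z}^p+\|g_T-g_{T'}\|_{q,z}^q\lesssim d_z(T,T')\,\langle F+|T|^p+|T'|^p\rangle_z^{1/2}.\tag{2.3}
$$

In particular, if $\langle F\rangle_z\le1$ and $A_T(z)\le4$, then, with $d=d_z(T,T')$,

$$
\|T'\|_{p,z}^p\lesssim1+d^2,\qquad\text{and}\qquad|A_T(z)-A_{T'}(z)|\lesssim d^{\,c}\ \text{ if } d\le1.\tag{2.4}
$$

### 2.2. A nonlinear Christoffel function

Fix $n\ge1$. For $T\in\mathcal T_n$, the function $U_T(z)=e^{inz}T(z)$ is bounded and analytic in $\mathbb H$. A smooth real $v\perp\mathcal T_{n-1}$ can be written as $v=\operatorname{Re}(e^{inx}G)$, where $G(z)=2\sum_{k\ge0}\hat v(n+k)e^{ikz}$. Thus

$$
\langle Tv\rangle_z=\operatorname{Re}\,U_T(z)G(z).\tag{2.5}
$$

If $ny\ge1$, every $\zeta\in\mathbb C$ equals $U_T(z)$ for a single harmonic $T=2\operatorname{Re}(ae^{-inx})$ with $|a|\le2|\zeta|$. Consequently,

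$$
|U_T(z)|\le\|T\|_{p,z},\qquad\text{and}\qquad|G(z)|\lesssim\|v\|_{q,z}\ \text{ if } ny\ge1.\tag{2.6}
$$

Define

$$
\mathcal S_n=\{Q\in\mathcal T_n:g_Q\perp\mathcal T_{n-1}\},\qquad
\Phi_z(\zeta)=\min\{J_z(T):T\in\mathcal T_n,\ U_T(z)=\zeta\}.
$$

For $Q\in\mathcal S_n$, let $G_Q$ correspond to $v=g_Q$, and put $H_Q=U_QG_Q$. Then $H_Q$ is analytic and $\operatorname{Re}H_Q=A_Q$. Finally, let $\mathcal D=\{z:\langle F\rangle_z\le12\}$.

**Lemma 2.1.** (A) *The set $\mathcal S_n$ is a smooth surface, and $(z,Q)\mapsto(z,U_Q(z))$ is a diffeomorphism of $\mathbb H\times\mathcal S_n$ onto $\mathbb H\times\mathbb C$. The function $\Phi_z(\zeta)$ is smooth, and it is convex in $\zeta$. At $\zeta=re^{i\theta}=U_Q(z)$,*

$$
\Phi_z=J_z(Q),\qquad2\partial_\zeta\Phi_z=G_Q(z),\qquad r\partial_r\Phi_z-i\partial_\theta\Phi_z=H_Q(z).\tag{2.7}
$$

(B) *Let $z\in\mathcal D$ and $ny\ge1$. Then $\|Q\|_{p,z}\lesssim1+|U_Q(z)|$ on $\mathcal S_n$, and*

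$$
c|\zeta|^p-C\le\Phi_z(\zeta)\le C(1+|\zeta|)^p,\qquad|\nabla\Phi_z(\zeta)|\lesssim(1+|\zeta|)^{p-1}.\tag{2.8}
$$

*On any fixed bounded set,*

$$
|\nabla\Phi_z(\zeta)-\nabla\Phi_z(\zeta')|\lesssim|\zeta-\zeta'|^c,\qquad(\nabla\Phi_z(\zeta)-\nabla\Phi_z(\zeta'))\cdot(\zeta-\zeta')\gtrsim|\zeta-\zeta'|^{2p}.\tag{2.9}
$$

*Proof.* (A) The polynomials in $\mathcal T_n$ vanishing at $z$ form the space $(\cosh y-\cos(t-x))\mathcal T_{n-1}$. The periodic Poisson kernel is proportional to $(\cosh y-\cos(t-x))^{-1}$. Hence the Euler equation for $\Phi_z(\zeta)$ is $g_T\perp\mathcal T_{n-1}$, whatever $z$ is.

Since $J_z$ is coercive and has positive definite Hessian, the minimizer is unique and depends smoothly on $(z,\zeta)$. Formula (2.7) follows from (2.5).

(B) Comparing $Q$ with a single harmonic gives the bound for $\|Q\|_{p,z}$. Then (2.1) and (2.6) give (2.8). If $Q,Q'$ correspond to bounded $\zeta,\zeta'$ and $d=d_z(Q,Q')$, then (2.2), (2.3), (2.5) and (2.6) give

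$$
d^2\le\operatorname{Re}\,(\zeta-\zeta')(G_Q-G_{Q'})(z),\qquad|\zeta-\zeta'|^p+|(G_Q-G_{Q'})(z)|^q\lesssim d.
$$

These inequalities imply (2.9). ∎

By (2.1) and Harnack's inequality, we can fix $R=R(p)\ge1$ with the following property. If $\langle F\rangle_w\le1$ and $A_T(w)\le4$ at one point of a disc $|w-z|\le y/2$, then $|U_T|\le R$ on the whole disc. Put

$$
\beta(z,n)=\max_{|\zeta|\le R}|\partial_\theta\Phi_z(\zeta)|.
$$

For $p=2$ and large $ny$, this is essentially a localized Fourier coefficient of $f$ at frequency $n$.

Let $\bar\Phi_z$ be the average of $\Phi_z$ over rotations. Under the assumptions of (B), the gradients are Hölder continuous. So, on the disc $|\zeta|\le R$ and for $\delta\lesssim1$,

$$
\sup|\Phi_z-\bar\Phi_z|\le\delta\quad\text{implies}\quad\sup|\nabla(\Phi_z-\bar\Phi_z)|\lesssim\delta^c.\tag{2.10}
$$

When $f=0$ and $\rho=0$, the minimizer is the single harmonic $T$, because $|T|^{p-2}T\perp\mathcal T_{n-1}$. Its norm is $\|T\|_{p,z}=c_p|\zeta|(1+O(e^{-ny}))$. In general, $(p\Phi_z(\zeta))^{1/p}$ differs from this number by at most $\langle F\rangle_z^{1/p}$, by Minkowski's inequality. Hence

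$$
\beta(z,n)\lesssim\langle F\rangle_z^c+e^{-cny},\qquad z\in\mathcal D,\quad ny\ge1.\tag{2.11}
$$

### 2.3. A Bernstein–Szegő-type inequality

For a signed measure $\mu$ on $\mathcal S_n$, write $V_{\mu,z}(\zeta)=\int\log|\zeta-U_Q(z)|\,d\mu(Q)$.

**Lemma 2.2.** *There is a measure $\mathfrak m$ on $\mathcal S_n$ whose image $\mathfrak m_z$ under $Q\mapsto U_Q(z)$ has density $\frac1{2\pi}\Delta_\zeta\Phi_z$, for every $z$. For distinct $Q,Q'\in\mathcal S_n$,*

$$
\langle\log|Q-Q'|\rangle_z=\log|U_Q(z)-U_{Q'}(z)|.\tag{2.12}
$$

*If $\mu$ has compact support, $|\mu|\le\mathfrak m$, and $T\in\mathcal T_n$, then*

$$
(\Phi_z-V_{\mu,z})(U_T(z))\le J_z(T)-\int\langle\log|T-Q|\rangle_z\,d\mu(Q).\tag{2.13}
$$

*Moreover, the left-hand side is continuous and subharmonic in $z$.*

*Proof.* Consider the closed form $\Omega=\frac i\pi\partial\bar\partial\Phi$ on $\mathbb H\times\mathbb C$. This space is foliated by the graphs $\zeta=U_Q(z)$, $Q\in\mathcal S_n$. Let $X=\partial_z+U_Q'\partial_\zeta$ be the tangent vector of a graph.

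By (2.7), along each graph $\Phi$ is harmonic and $\partial_\zeta\Phi$ is analytic. This means that $\Omega(X,\bar X)=\Omega(\partial_\zeta,\bar X)=0$, so the graphs are tangent to the kernel of $\Omega$. Being closed, $\Omega$ is the pull-back of a two-form $\mathfrak m$ on $\mathcal S_n$. Restricting to $\{z\}\times\mathbb C$ identifies $\mathfrak m_z$. Since $\Phi_z$ is convex, we also have $\Omega\ge0$.

Restrict $\Omega$ to the graph of $U_T$. The result is nonnegative, and it is the pull-back of $\mathfrak m$ by the map sending $z$ to the unique $Q\in\mathcal S_n$ with $Q(z)=T(z)$. Let $Z_Q$ be the counting measure of the zeros of $T-Q$ in $\mathbb H$. By Sard's theorem, these zeros are simple for almost every $Q$. The area formula gives

$$
\frac1{2\pi}\Delta_z\big[\Phi_z(U_T(z))\big]=\int Z_Q\,d\mathfrak m(Q).
$$

The Laplacian of the left-hand side of (2.13) is therefore $2\pi\int Z_Q\,d(\mathfrak m-\mu)\ge0$. Continuity holds because $\mu$ has bounded density.

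The function $J_z(T)-\Phi_z(U_T(z))$ is nonnegative and superharmonic. By the Riesz decomposition theorem, it dominates its Green potential $\int b_Q(z)\,d\mathfrak m(Q)$, where $b_Q\ge0$ is the Green potential of $Z_Q$. Hence it dominates $\int b_Q\,d\mu$. By Jensen's formula,

$$
b_Q(z)=\langle\log|T-Q|\rangle_z-\log|U_T(z)-U_Q(z)|
$$

whenever $T-Q$ has degree exactly $n$.

Two distinct elements of $\mathcal S_n$ cannot differ by an element of $\mathcal T_{n-1}$, since then $\int(Q-Q')(g_Q-g_{Q'})=0$. So at most one $Q$ is exceptional, and (2.13) follows. Finally, $Q-Q'$ has no zeros in $\mathbb H$ by Lemma 2.1, which gives (2.12). ∎

For $z\in\mathcal D$, $ny\ge1$ and $r\le1$, Green's formula together with (2.8) and (2.9) gives

$$
\mathfrak m_z(B(\zeta,r))\lesssim(1+|\zeta|)^{p-1}r,\qquad\text{and}\qquad\mathfrak m_z(B(\zeta,r))\gtrsim r^{2p}\ \text{ for bounded }\zeta.\tag{2.14}
$$

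## 3. A Bessel-type inequality

Let $0<\varepsilon\le1/2$. We call a pair $(z,n)$ *$\varepsilon$-resonant* if $\langle F\rangle_z\le1$, $ny\ge1$ and $\beta(z,n)\ge\varepsilon$. Pairs will be written $a=(z_a,n_a)$, with $z_a=x_a+iy_a$.

### 3.1. Weighted capacity

We first recall two facts from potential theory. For compactly supported measures on $\mathbb C$, put

$$
V_\nu(\zeta)=\int\log|\zeta-\zeta'|\,d\nu(\zeta'),\qquad I(\mu,\nu)=\int V_\nu\,d\mu,\qquad I(\nu)=I(\nu,\nu).
$$

If a signed measure $\lambda$ has total mass zero and $|\lambda|$ has finite energy, then (see [13])

$$
I(\lambda)=-\frac1{2\pi}\int_{\mathbb C}|\nabla V_\lambda|^2\le0.\tag{3.1}
$$

**Proposition 3.1.** (See [13, Ch. I], [9, §4].) *Let $\Phi$ be a smooth convex function satisfying (2.8), and let $t>0$. There are a constant $c_t$ and a compactly supported measure $\nu_t$ of mass $t$, with $0\le\nu_t\le\frac1{2\pi}\Delta\Phi$, having the following properties. The function $V_{\nu_t}+c_t$ is the largest subharmonic minorant of $\Phi$ that is at most $t\log|\zeta|+O(1)$ at infinity. It equals $\Phi$ on $\operatorname{supp}\nu_t$.*

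The following lemma replaces orthogonality between different degrees.

**Lemma 3.1.** *There is $K$, $1\le K\le\varepsilon^{-C}$, with the following property. To every $\varepsilon$-resonant pair $a$ one can assign a harmonic function $\mathcal E_a$ and a continuous subharmonic function $\mathcal L_a$ on $\mathbb H$ so that*

$$
\mathcal L_a(z_a)-\mathcal E_a(z_a)\ge2,
$$

*and, for all $z\in\mathcal D$,*

$$
\mathcal E_a(z)\ge-K;\qquad\mathcal L_a(z)\le K\ \text{ if } n_ay\ge1;\qquad\mathcal E_a(z)\ge\mathcal L_b(z)\ \text{ if }(n_b-n_a)y\ge K.\tag{3.2}
$$

*Proof.* **Step 1.** Let $\Phi=\Phi_{z_a}$, with $n=n_a$. Put $\nu_0=0$, $e_0=0$, and

$$
e_t=\int\Phi\,d\nu_t-\tfrac12I(\nu_t)=tc_t+\tfrac12I(\nu_t).
$$

There is $t_0=t_0(p)$ such that $V_{\nu_{t_0}}+c_{t_0}=\Phi$ for $|\zeta|\le R$. To see this, take $c,C$ from the lower bound in (2.8). Choose $r_0>R$ so large that every tangent plane $\ell$ of $\Phi$ over this disc satisfies $\ell<cr_0^p-C$ on $|\zeta|=r_0$. With $t_0=pcr_0^p$, the function $h=cr_0^p-C+t_0\log(|\zeta|/r_0)$ lies below $\Phi$. The function equal to $\max(h,\ell)$ for $|\zeta|\le r_0$ and to $h$ outside is then an admissible minorant, which proves the claim.

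For $t\le t_0$, the supports of the $\nu_t$ lie in a fixed disc. Indeed, averaging over the unit circle gives $c_t\le C$. At a point of the support with largest modulus $r$, we then have $cr^p\le C+t\log2r$.

**Step 2.** Let $\eta$ be small. Choose $s\asymp\eta^{2p+1}$ with $t_0/s\in\mathbb N$. From now on, $t$ runs over $\{0,s,\dots,t_0-s\}$.

Let $\psi(t)=\min(\Phi-t\log|\zeta|)$. This minimum is attained at a bounded point $\zeta_t$. Take a closed disc of radius $\eta$ whose point nearest to the origin is $\zeta_t$. On this disc, $\Phi-t\log|\zeta|\le\psi(t)+C\eta$.

Let $\sigma_t$ be the restriction of $\mathfrak m_{z_a}$ to the disc, normalized to have mass $s$. By (2.14), $\sigma_t\le C\eta\,\mathfrak m_{z_a}$ and $I(\sigma_t)\ge-C\eta s$. The signed measure $\mu_t=\nu_{t+s}-\sigma_t$ has mass $t$ and total variation at most $2t_0$, and $|\mu_t|\le\mathfrak m_{z_a}$. Put

$$
l_t=t(\Phi-V_{\mu_t})(0)+\tfrac12I(\mu_t).
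$$

Using $V_{\nu_{t+s}}+c_{t+s}\le\Phi$ at the origin and on $\operatorname{supp}\sigma_t$, we get

$$
l_t\ge e_{t+s}-\int(\Phi-t\log|\zeta|)\,d\sigma_t+\tfrac12I(\sigma_t)\ge e_{t+s}-s\psi(t)-C\eta s.
$$

Hence

$$
\sum_t(l_t-e_t)\ge e_{t_0}-s\sum_t\psi(t)-C\eta.\tag{3.3}
$$

Let $\nu=\nu_{t_0}$, let $\bar\nu$ be its average over rotations, and put $\chi(r)=\nu\{|\zeta|\le r\}$. Then

$$
I(\nu,\bar\nu)=I(\bar\nu)=2\int\chi(|\zeta|)\log|\zeta|\,d\nu.
$$

The image of $\nu$ under $\chi(|\zeta|)$ is Lebesgue measure on $[0,t_0]$. By (3.1) and Step 1,

$$
\begin{aligned}
e_{t_0}&=\int\big(\Phi-\chi(|\zeta|)\log|\zeta|\big)d\nu-\tfrac12I(\nu-\bar\nu)\\
&\ge s\sum_t\psi(t)-Cs+\frac1{4\pi}\int_{|\zeta|\le R}|\nabla(\Phi-\bar\Phi)|^2.
\end{aligned}
$$

The last integral is at least $\varepsilon^C$, by resonance and (2.9). Taking $\eta$ to be a sufficiently high power of $\varepsilon$, we obtain from (3.3)

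$$
\sum_t(l_t-e_t)\ge3\delta,\qquad\delta=\varepsilon^C.\tag{3.4}
$$

The numbers $\eta,s,\delta$ do not depend on $a$.

**Step 3.** Transfer $\nu_t$ and $\mu_t$ to $\mathcal S_{n_a}$ by Lemma 2.1. For measures on polynomials, put $I_z(\mu,\nu)=\iint\langle\log|T-Q|\rangle_z\,d\mu(Q)\,d\nu(T)$. Define

$$
e_{a,t}(z)=\int J_z\,d\nu_t-\tfrac12I_z(\nu_t),\qquad l_{a,t}(z)=t(\Phi_z-V_{\mu_t,z})(0)+\tfrac12I_z(\mu_t).
$$

By Lemma 2.2, the first function is harmonic, the second is continuous and subharmonic, and their values at $z_a$ are $e_t$ and $l_t$.

Let $z\in\mathcal D$. We have $J_z(T)\ge c\|T\|_{p,z}^p-C$ and $\langle\log|T-Q|\rangle_z\le\log(1+\|T\|_{p,z})+\log(1+\|Q\|_{p,z})$. Hence $e_{a,t}(z)\ge-C$.

Next, apply (3.1) to the difference between the image of $\mu_t$ at $z$ and the uniform measure of mass $t$ on the unit circle. For $n_ay\ge1$, this and (2.14) give

$$
l_{a,t}(z)\le t\Phi_z(0)+t\int\log^+\frac1{|\zeta|}\,d\mathfrak m_z\le C.
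$$

Now let $b$ be another resonant pair, with $(n_b-n_a)y\ge1$. Write $\nu$ for the measure $\nu_t$ of $a$, and $\mu$ for the measure $\mu_t$ of $b$. For almost every real $\xi$, their images under $T\mapsto T(\xi)$ have finite energy, by (2.12). Applying (3.1) to these images and integrating in $\xi$, we get

$$
I_z(\nu)+I_z(\mu)\le2I_z(\mu,\nu).
$$

Therefore (2.13), with $n=n_b$, gives

$$
e_{a,t}(z)\ge\int(\Phi_z-V_{\mu,z})(U_T(z))\,d\nu(T)+\tfrac12I_z(\mu).
$$

Here $T\in\mathcal T_{n_a}$, so $|U_T(z)|\le e^{-(n_b-n_a)y}\|T\|_{p,z}$. Also,

$$
\big|\log|\zeta'-\zeta|-\log|\zeta'|\big|\le|\zeta|^{1/2}\big(|\zeta'|^{-1/2}+|\zeta'-\zeta|^{-1/2}\big).
$$

By (2.8) and (2.14), the values of $\Phi_z-V_{\mu,z}$ at $\zeta$ and at $0$ thus differ by at most $C|\zeta|^{1/2}(1+|\zeta|)^{p-1/2}$. Consequently,

$$
\sum_te_{a,t}(z)\ge\sum_tl_{b,t}(z)-e^{-(n_b-n_a)y/2}h_a(z),\qquad h_a(z)=C\sum_t\int(1+\|T\|_{p,z}^p)\,d\nu_t(T).
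$$

The function $h_a$ is positive and harmonic. By Step 1 and Lemma 2.1(B), $h_a(z_a)\lesssim1/s$. Choose $\kappa=c\delta s$ so that $\kappa h_a(z_a)\le\delta$. In view of (3.4), the functions

$$
\mathcal E_a=\delta^{-1}\Big(\sum_te_{a,t}+\kappa h_a\Big),\qquad\mathcal L_a=\delta^{-1}\sum_tl_{a,t}
$$

have all the required properties. ∎

### 3.2. Covering the resonant pairs

**Lemma 3.2.** *Let $M=\varepsilon^{-C_1}$, where $C_1=C_1(p)$ is sufficiently large, and let $N\in\mathbb N$. Consider the $\varepsilon$-resonant pairs with $|x|\le6$, $y\le2$ and $M/y\le n\le N$. There is a finite family $\mathcal A$ of them such that each of these pairs satisfies, for some $a\in\mathcal A$,*

$$
y\le y_a,\qquad|x-x_a|<My_a,\qquad|n-n_a|y<M.\tag{3.5}
$$

*Moreover,*

$$
\sum_{a\in\mathcal A}y_a\le\varepsilon^{-C}|\{\mathcal MF>\varepsilon^C\}|.\tag{3.6}
$$

*Proof.* The pairs in question form a compact set. Select a pair $a$ with largest $y$, remove all pairs satisfying (3.5), and repeat. The process stops, because $y\ge M/N$. Distinct selected pairs satisfy

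$$
|x_a-x_b|\ge M\max(y_a,y_b)\quad\text{or}\quad|n_a-n_b|\min(y_a,y_b)\ge M.\tag{3.7}
$$

On the circle $|z-z_a|=y_a/2$ we have $\langle F\rangle_z\le3$, and hence $\mathcal L_a-\mathcal E_a\le2K$. The mean of $\mathcal L_a-\mathcal E_a$ over this circle is at least $2$. So the part $\Lambda_a$ of the circle where $\mathcal L_a-\mathcal E_a\ge1$ has relative length at least $1/(2K)$.

Let $Z$ be Brownian motion started at $8i$ and killed on $\mathbb R$. We say that $a$ is *visited* when $Z$ first hits $\Lambda_a$. The motion reaches the disc $|z-z_a|\le y_a/4$ with probability $\gtrsim y_a$, and then hits $\Lambda_a$ with probability $\gtrsim1/K$. Thus

$$
\sum_ay_a\lesssim K\,\mathbb E[\text{number of visits}].\tag{3.8}
$$

We group the visits into *runs*. A run starts at a visit. During a run, we keep a list of the pairs visited in it, ordered by degree. The list also contains two fictitious elements: one of degree $0$ with $\mathcal E\equiv K$, and one of degree $\infty$ with $\mathcal L\equiv-K$.

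Consecutive elements $a,b$ of the list form a *gap*, whose weight is $\mathcal E_a(Z)-\mathcal L_b(Z)$. When $(n_b-n_a)\operatorname{Im}Z$ first falls to $K$, the gap is *closed* and its weight is frozen. The run is interrupted as soon as one of the following occurs:

1. $\langle F\rangle_Z=12$;
2. $|Z-z_a|=My_a/2$ for a listed pair $a$;
3. $(n_b-n_a)\operatorname{Im}Z=M/2$ for a closed gap.

After an interruption, the next visit starts a new run.

Suppose that a pair $a'$ is visited during a run. Since event 2 has not occurred, the first alternative in (3.7) fails for $a'$ and every listed pair $a$. Hence $|n_{a'}-n_a|\operatorname{Im}Z\ge M/2>K$. The same is true for the fictitious elements. Since event 3 has not occurred, $n_{a'}$ lies in an open gap and divides it into two open gaps. The total weight then decreases by $\mathcal L_{a'}(Z)-\mathcal E_{a'}(Z)\ge1$.

By (3.2), the total weight is nonnegative. Between visits it is a local supermartingale, and its initial value is $2K$. So the conditional expectation of the number of visits in a run is at most $2K$.

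The processes $\langle F\rangle_Z$ and $\operatorname{Im}Z$ are nonnegative local martingales. Hence event 1 has probability at most $1/4$, and event 3 has probability at most $2K/M$ for each gap. Event 2 has probability $O(1/M)$ for each listed pair. A run is therefore interrupted with conditional probability at most $1/4+CK^2/M\le1/2$. It follows that

$$
\mathbb E[\text{number of visits}]\le4K\,\mathbb P(\text{there is a visit}).
$$

Finally, (2.11) gives $\langle F\rangle_{z_a}\ge\varepsilon^C$. With a larger $C$, the set $\{\mathcal MF>\varepsilon^C\}$ therefore contains $[x_a-y_a,x_a+y_a]$. After any visit, $Z$ ends in this set with probability $\gtrsim1$. Hence $\mathbb P(\text{there is a visit})\lesssim|\{\mathcal MF>\varepsilon^C\}|$, and (3.6) follows from (3.8). ∎

## 4. Extremal polynomials in the absence of resonance

Let $\mathcal G=\{x:\mathcal MF(x)\le\gamma\}$. For $x\in\mathcal G$, we have $\langle F\rangle_w\le C\gamma$ in the cone $|\operatorname{Re}w-x|\le\operatorname{Im}w$. We assume that $C\gamma\le1$. The constants in this section do not depend on $\gamma$.

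A pair $(z,n)$ with $y\le1$ is called *$\varepsilon$-regular* if $x\in\mathcal G$, $ny\ge2$, and $\beta(w,n)<\varepsilon$ at all points of this cone with $y/2\le\operatorname{Im}w\le2$. Regularity is preserved when $y$ increases, up to $y=1$.

Suppose that $(z,n)$ is $\varepsilon$-regular, $Q\in\mathcal S_n$, and $A_Q\le4$ at some point of the disc $|w-z|\le y/4$. By (2.7) and the choice of $R$, we have $|\operatorname{Im}H_Q|\le\varepsilon$ on the disc $|w-z|\le y/2$. Hence

$$
|\operatorname{Im}H_Q(w)|\le\varepsilon,\qquad y|H_Q'(w)|\lesssim\varepsilon\qquad\text{for }|w-z|\le y/4.\tag{4.1}
$$

### 4.1. Polynomials of one degree

In the next lemma it is essential that the exceptional set does not depend on $Q$.

**Lemma 4.1.** *Let $B>0$ and $\varepsilon\le\varepsilon_0(B,p)$. Let $n\ge1$, $z_0=x_0+iy_0$ with $y_0\le1$, and $I_0=[x_0-y_0/4,x_0+y_0/4]$. There is a set $X\subset I_0$, $|X|\le\varepsilon^By_0$, with the following property. If $x\in I_0\setminus X$, $y_2\le y_1\le y_0$, and $(x+iy_2,n)$ is $\varepsilon$-regular, then for all $Q\in\mathcal S_n$ and $b\in[1,2]$*

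$$
A_Q(x+iy_1)\le b\quad\text{implies}\quad A_Q(x+iy_2)\le b+\varepsilon^c.
$$

*The exponent $c$ does not depend on $B$.*

*Proof.* Call $z$ *admissible* if $x\in I_0$, $y\le y_0$, and $(z,n)$ is $\varepsilon$-regular. We may assume that admissible points exist. Then $\langle F\rangle_{z_0}\le1$, $ny_0\ge2$ and $\beta(z_0,n)<\varepsilon$.

**Step 1.** Fix $Q\in\mathcal S_n$ with $A_Q(z_0)\le3$, and put $h=H_Q-H_Q(z_0)$. We claim that $|\operatorname{Re}h|\le\sqrt\varepsilon$ at all admissible points, except over a set of $x$ of measure $\lesssim e^{-c/\sqrt\varepsilon}y_0$.

Over each exceptional $x$, take the highest admissible point where $|\operatorname{Re}h|=\sqrt\varepsilon$. Estimate (4.1) applies at this point and at all admissible points above it. In particular, its height is at most $y_0/2$.

Take finitely many such points $z_j$ for which the intervals $[x_j-y_j,x_j+y_j]$ are disjoint. Form the union of the triangles $\{y_j+4|x-x_j|\le y\le y_0\}$. By (4.1), $|\operatorname{Im}h|\le2\varepsilon$ on this union, and $|h|\lesssim\varepsilon$ on its upper boundary. On its lower boundary $\Gamma$ we have $dz=(1\pm4i)dx$, and so

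$$
\operatorname{Re}\big(e^{\pm h/(20\varepsilon)}dz\big)\ge\tfrac12e^{\pm\operatorname{Re}h/(20\varepsilon)}dx.
$$

Cauchy's theorem gives $\int_\Gamma e^{|\operatorname{Re}h|/(20\varepsilon)}dx\lesssim y_0$.

By disjointness, for $|x-x_j|\le y_j/20$ the curve $\Gamma$ follows the $j$-th triangle. There $|\operatorname{Re}h|\ge\sqrt\varepsilon-C\varepsilon$, by (4.1). Thus $\sum y_j\lesssim e^{-c/\sqrt\varepsilon}y_0$, and Vitali's covering lemma proves the claim.

**Step 2.** Let $b\in\varepsilon\mathbb Z\cap[1,5/2]$. Choose $r>0$ so that $r\partial_r\Phi_{z_0}=b$ at the point $\zeta=r$. Then $r\le R$. By (2.10), $A_Q(z_0)=b+O(\varepsilon^c)$ on the Jordan curve

$$
\Gamma_b=\{Q\in\mathcal S_n:|U_Q(z_0)|=r\}.
$$

Let $Q_{k,j}\in\Gamma_b$ correspond to $\zeta_j=re^{2\pi ij/2^k}$, and put $G_j=G_{Q_{k,j}}(z_0)$. By (2.2), (2.5) and cyclic summation by parts,

$$
\sum_jd_{z_0}(Q_{k,j},Q_{k,j+1})^2\le-\operatorname{Re}\sum_j(\zeta_{j+1}-2\zeta_j+\zeta_{j-1})G_j\lesssim2^{-k}.
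$$

Hence $\Sigma(z)=\sum_{k\ge1}2^{k/2}\sum_jd_z(Q_{k,j},Q_{k,j+1})^2$ is the Poisson integral of a nonnegative function, and $\Sigma(z_0)\lesssim1$. By the maximal theorem, $\Sigma(x+iy)\le\varepsilon^{-B-2}$ for all $y\le y_0$, except for $x$ in a subset of $I_0$ of measure $\lesssim\varepsilon^{B+2}y_0$.

Fix $k$ with $2^k\asymp\varepsilon^{-2B-9}$. At the points where this bound for $\Sigma$ holds, successive dyadic approximation shows that every $Q\in\Gamma_b$ lies within $d_z$-distance $C\varepsilon^{-B/2-1}2^{-k/4}\le\varepsilon$ of some $Q_{k,j}$.

Apply Step 1 to these $2^k$ polynomials, and let $X$ be the union of all the exceptional sets, over all $b$. Then $|X|\le\varepsilon^By_0$. By (2.4), after decreasing $c$,

$$
|A_Q(z)-b|\le\varepsilon^c\qquad\text{for all }Q\in\Gamma_b\text{ and all admissible }z\text{ with }x\notin X.\tag{4.2}
$$

**Step 3.** Let $Q^w\in\mathcal S_n$ be the polynomial vanishing at $w$. It depends continuously on $w$, and $A_{Q^w}(w)=0$. For $w=z_0$ it lies inside $\Gamma_b$. Move $w$ horizontally to $x+iy_0$, and then down to a point $z$ as in (4.2). By (4.1) and (4.2), $Q^w$ never meets $\Gamma_b$. Thus the image of $\Gamma_b$ under $Q\mapsto U_Q(z)$ surrounds the origin.

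By convexity, the function $r\partial_r\Phi_z$ increases along each ray once it is positive. If $A_Q(z)<b-\varepsilon^c$, the segment from $0$ to $U_Q(z)$ therefore misses the image of $\Gamma_b$, so $Q$ lies inside $\Gamma_b$. If $A_Q(z)>b+\varepsilon^c$, the outward ray from $U_Q(z)$ misses it, so $Q$ lies outside.

Lying inside $\Gamma_b$ is a property of $Q$ that does not involve $z$. Apply the first statement at $x+iy_1$ and the second at $x+iy_2$, using the first grid value exceeding the given bound by more than $\varepsilon^c$. The lemma follows, with a smaller $c$. ∎

### 4.2. Polynomials of neighbouring degrees

**Lemma 4.2.** *Let $x\in\mathcal G$ and $z_k=x+iy_k$, $k=1,2$, with $y_2\le y_1$. Suppose that $\min(m,n)y_2\ge1$ and $|m-n|y_1\le\varepsilon\le\varepsilon_0(p)$. Let $P\in\mathcal S_m$ satisfy $A_P(z_k)\le4$ for $k=1,2$. Then the polynomial $Q\in\mathcal S_n$ with $Q(z_2)=P(z_2)$ satisfies*

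$$
|A_Q(z_k)-A_P(z_k)|\lesssim\varepsilon^c,\qquad k=1,2.
$$

*Proof.* We first improve Harnack's inequality. There is $\kappa=\kappa(p)<1$ such that every $Q\in\mathcal S_n$ satisfies

$$
\|Q\|_{p,x+iY}^p\lesssim(Y/y)^\kappa\big(1+\|Q\|_{p,x+iy}^p\big),\qquad1/n\le y\le Y.\tag{4.3}
$$

By (2.1) and (2.6), there is $K_1\ge2$ such that $|H_Q(w)|\le K_1(\operatorname{Re}H_Q(w)+K_1\langle F\rangle_w)$ whenever $n\operatorname{Im}w\ge1$. Define $\kappa\in(0,1)$ by $\cos(\pi\kappa^2/2)=1/K_1$.

Let $z=x+iY$ with $nY\ge\frac{1+\kappa}{1-\kappa}$. On the disc $|w-z|\le\kappa|w-\bar z|$, Harnack's inequality gives $\langle F\rangle_w\lesssim1$. For a large constant $K_2$, the function $\tilde H=H_Q+K_2$ therefore satisfies $1+|\tilde H|\le K_1\operatorname{Re}\tilde H$ on this disc. Hence $|\arg\tilde H|\le\pi\kappa^2/2$ there.

The Schwarz lemma, applied to $\tilde H^{1/\kappa^2}$, gives $Y|\tilde H'(z)/\tilde H(z)|\le\kappa$. Also $|\tilde H(z)|\asymp1+\|Q\|_{p,z}^p$. Integrating in $Y$ proves (4.3), the remaining range $nY\asymp1$ being covered by Harnack's inequality.

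If $m=n$, then $Q=P$. So let $s=|m-n|\ge1$, $u=Q-P$, and $v=g_Q-g_P$. Write $U(w)=e^{i\max(m,n)w}u(w)$ and $v(t)=\operatorname{Re}(e^{i\min(m,n)t}G(t))$, as in Section 2.2. Then

$$
\langle uv\rangle_{z_2}=\operatorname{Re}\frac{y_2}\pi\int_{\mathbb R}\frac{e^{-isw}U(w)G(w)}{(w-z_2)(w-\bar z_2)}\,dw.
$$

Since $U(z_2)=0$, we may move the contour to $\operatorname{Im}w=2/s$ without a residue. On this line, (2.1) and (2.6) give $|U(w)G(w)|\lesssim\langle h\rangle_w$, where $h=F+|P|^p+|Q|^p$. The semigroup property of the Poisson kernel yields

$$
\langle uv\rangle_{z_2}\lesssim sy_2\langle h\rangle_{x+3i/s}.
$$

Since $uv\ge0$, Harnack's inequality gives $\langle uv\rangle_{z_k}\le(y_k/y_2)\langle uv\rangle_{z_2}$. Put $d=d_{z_k}(P,Q)$. By (2.2), (4.3) for both $P$ and $Q$, and (2.4),

$$
d^2\lesssim sy_k\langle h\rangle_{x+3i/s}\lesssim(sy_k)^{1-\kappa}\big(1+\|P\|_{p,z_k}^p+\|Q\|_{p,z_k}^p\big)\lesssim\varepsilon^{1-\kappa}(1+d^2).
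$$

Thus $d^2\lesssim\varepsilon^{1-\kappa}$, and (2.4) completes the proof. ∎

## 5. Maximal inequalities and smoothness of best approximants

### 5.1. The main theorem

**Theorem 5.1.** *Let $1<p<\infty$, and let $f\in L_p(\mathbb T)$ be real. Then $P_n(f)\to f$ almost everywhere, and*

$$
|\{P^*f>\lambda\}|\le C_p\lambda^{-p}\|f\|_p^p,\qquad\lambda>0.
$$

*If $f\in L_r(\mathbb T)$ with $p<r<\infty$, then $\|P^*f\|_r\le C_{p,r}\|f\|_r$.*

*Proof.* First let $f$ and $\rho$ be as in Section 2, and let $P_m$ minimize $\int\varphi(T-f)$ over $\mathcal T_m$. Then $\|P_m\|_p^p\lesssim\|F\|_1$, and $P_m\in\mathcal S_m$ for $m\ge1$. We prove that for every $D>0$, uniformly in $N$,

$$
\Big|\Big\{\max_{m\le N}|P_m|>C_D\Big\}\Big|\le C_D\sum_{k\ge0}2^{-kD}|\{\mathcal MF>2^{-k}\}|.\tag{5.1}
$$

**Step 1: the exceptional set.** We choose, in this order, a large $B$, a large integer $j_0$, and a small $\gamma$, all depending only on $p$ and $D$.

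Put $\varepsilon_j=2^{-j}$ and $M_j=\varepsilon_j^{-C_1}$. For $j>j_0$, let $\mathcal A_j$ be the family given by Lemma 3.2 with $\varepsilon=\varepsilon_j$. If $\gamma$ is small enough, then by (2.11) no $\varepsilon_{j_0}$-resonant pair with $ny\ge M_{j_0}$ lies in a cone over $\mathcal G$. We put $\mathcal A_{j_0}=\varnothing$.

For each $a\in\mathcal A_j$, cover the interval $|x-x_a|\le2M_jy_a$ by $O(M_j)$ intervals $I_0$ with $y_0=\min(y_a,1)$. Apply Lemma 4.1 to each of them, with $n=n_a$ and $\varepsilon=\varepsilon_{j-1}$. By (3.6), the resulting sets $X$ have total measure

$$
\lesssim\sum_{j>j_0}\varepsilon_{j-1}^B\varepsilon_j^{-C}|\{\mathcal MF>\varepsilon_j^C\}|.
$$

For large $B$, this sum and $|\mathbb T\setminus\mathcal G|$ are bounded by the right-hand side of (5.1).

Fix $x\in\mathcal G\cap[-\pi,\pi]$ outside all the sets $X$. It remains to bound $P_m(x)$. Since $\|F\|_1\lesssim\gamma$, the constant $P_0$ is bounded. Fix $1\le m\le N$ and write $P=P_m$. We have $A_P(x+i)\lesssim\gamma$, so we may assume that $A_P(x+i)\le1$.

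**Step 2: stopping heights.** For $j\ge j_0$, let $Y_j$ be the largest $y\le1$ such that either $my\le4M_j$, or some $a\in\mathcal A_j$ satisfies

$$
|x-x_a|\le2M_jy_a,\qquad y\le2y_a,\qquad|m-n_a|y\le4M_j.\tag{5.2}
$$

We claim that

$$
(x+iy,n)\text{ is }\varepsilon_j\text{-regular whenever }Y_j<y\le1,\ n\le N,\ |n-m|y\le1.\tag{5.3}
$$

Indeed, $ny>4M_j-1$. If regularity failed, there would be an $\varepsilon_j$-resonant pair $(x'+iy',n)$ with $|x'-x|\le y'$, $y/2\le y'\le2$, and hence $ny'\ge M_j$. For $j=j_0$ this is impossible. For $j>j_0$, property (3.5) of this pair implies (5.2), contrary to $y>Y_j$.

**Step 3: induction over the levels.** Let $b_j=1+\sum_{k>j}\varepsilon_k^{c_0}$, where $c_0=c_0(p)>0$ is small. We take $j_0$ so large that $b_{j_0}\le3/2$. We show by downward induction on $j$ that

$$
A_P(x+iy)\le b_j\qquad\text{for }Y_j\le y\le1.\tag{5.4}
$$

For large $j$ we have $Y_j=1$, and (5.4) holds by Step 1.

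Assume (5.4) for some $j>j_0$. By continuity, it suffices to prove $A_P(x+iy_2)\le b_{j-1}$ for those $y_2\in(Y_{j-1},Y_j)$ for which $A_P(x+iy)\le2$ on $[y_2,1]$.

Put $y_1=\varepsilon_jY_j/(4M_j)$. By (5.3), the pair $(x+iy_2,m)$ is $\varepsilon_{j-1}$-regular. Integrating (4.1), we get

$$
A_P(x+iy)\le b_j+Cj\varepsilon_j\qquad\text{for }\max(y_1,y_2)\le y\le Y_j.
$$

This settles the case $y_2\ge y_1$.

Let $y_2<y_1$. Then $my_1>4M_{j-1}$, and so $mY_j>4M_j$. Hence (5.2) holds at $y=Y_j$ for some $a\in\mathcal A_j$. Put $n=n_a$. We have $|m-n|y_1\le\varepsilon_j$ and $y_1\le\min(y_a,1)$. By (5.3), the pair $(x+iy_2,n)$ is $\varepsilon_{j-1}$-regular.

Let $Q\in\mathcal S_n$ agree with $P$ at $x+iy_2$. We pass from $P$ to $Q$ at height $y_1$ by Lemma 4.2, descend to height $y_2$ by Lemma 4.1, and return to $P$ by Lemma 4.2. This gives

$$
A_P(x+iy_2)\le b_j+Cj\varepsilon_j+C\varepsilon_j^c\le b_{j-1},
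$$

and (5.4) is proved.

**Step 4: conclusion.** Take $y=Y_{j_0}=\min(1,4M_{j_0}/m)$. By (5.4) and (2.1), $\|P\|_{p,x+iy}\lesssim1$. The de la Vallée Poussin kernel on $\mathbb R$ that reproduces $\mathcal T_m$ is $O(m/(1+m^2t^2))$. Since $1\le my\le4M_{j_0}$, it is dominated by a multiple of the Poisson kernel at height $y$. Hence $|P(x)|\le C_D$, which proves (5.1).

Apply (5.1) to $(f/\lambda,\rho/\lambda)$. With $D=2$, the weak type of $\mathcal M$ gives

$$
\Big|\Big\{\max_{m\le N}|P_m|>\lambda\Big\}\Big|\lesssim\lambda^{-p}\|F\|_1.
$$

With $D>r/p$, integration in $\lambda$ gives $\|\max_{m\le N}|P_m|\|_r^p\le C_{p,r}\|F\|_{r/p}$.

By uniqueness and finite dimensionality, each $P_m$ depends continuously on $(f,\rho)\in L_p\times[0,\infty)$. We let $\rho\to0$, approximate $f$ by smooth functions, and then let $N\to\infty$. This proves both maximal inequalities.

Finally, if $T\in\mathcal T_n$ and $m\ge n$, then

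$$
P_m(f)-T=P_m(f-T).\tag{5.5}
$$

Taking $T=P_n(f)$, we obtain

$$
\Big|\Big\{\sup_{m\ge n}|f-P_m(f)|>\lambda\Big\}\Big|\lesssim\lambda^{-p}E_n(f)_p^p.
$$

The right-hand side tends to zero, so $P_n(f)\to f$ almost everywhere. ∎

### 5.2. Smoothness of best approximants

As before, $P_m(f)$ denotes the best approximant in $L_p$.

**Corollary 5.1.** *Let $1<p<r<\infty$, let $k,n\in\mathbb N$, and let $f\in L_r(\mathbb T)$ be real. Then*

$$
\Big\|\sup_{m\ge n}|f-P_m(f)|\Big\|_r\asymp E_n(f)_r,
$$

*and the equivalence (1.3) holds. The constants depend only on $p,r,k$.*

*Proof.* Let $T\in\mathcal T_n$ be the best approximant of $f$ in $L_r$. The first assertion follows from (5.5) and Theorem 5.1.

The pointwise Bernstein inequality $|S^{(k)}|\lesssim m^k\mathcal MS$, $S\in\mathcal T_m$, gives

$$
|(P_m(f)-T)^{(k)}|\lesssim m^k\mathcal M\big(P^*(f-T)\big),\qquad m\ge n.\tag{5.6}
$$

So the left-hand side of (1.3) is $\lesssim E_n(f)_r+n^{-k}\|T^{(k)}\|_r$. By the Jackson and Nikolskii–Stechkin inequalities (see [5, Ch. 7], [11]), this is $\lesssim\omega_k(f,1/n)_r$. The reverse estimate follows from the term $m=n$ alone. ∎

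**Corollary 5.2.** *Let $1<p<\infty$, $\tau=\max(p,2)$, and let $f\in W_\tau^k(\mathbb T)$ be real. Then $P_n(f)^{(k)}\to f^{(k)}$ almost everywhere.*

*Proof.* Let $T_j\in\mathcal T_{2^j}$ be the de la Vallée Poussin means of $f$. Then $T_j^{(k)}\to f^{(k)}$ almost everywhere. Since $\tau\ge2$, we have $W_\tau^k\subset B_{\tau,\tau}^k$, and so $\sum_j2^{jk\tau}\|f-T_j\|_\tau^\tau<\infty$.

Estimate (5.6) holds for every $T\in\mathcal T_n$, and $\mathcal M$ is bounded on weak $L_\tau$. Hence Theorem 5.1 gives

$$
\Big|\Big\{\max_{2^j\le m<2^{j+1}}|P_m(f)^{(k)}-T_j^{(k)}|>\lambda\Big\}\Big|\le C_{p,k}\lambda^{-\tau}2^{jk\tau}\|f-T_j\|_\tau^\tau.
$$

The Borel–Cantelli lemma completes the proof. ∎

## 6. Optimality

The condition $p>1$ in Theorem 5.1 cannot be dropped.

**Theorem 6.1.** *There are a bounded real function $f$ and polynomials $P_n\in\mathcal T_n$ of best $L_1$ approximation to $f$ such that $\sup_n|P_n(x)|=\infty$ almost everywhere.*

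*Proof.* Let $s(x)=\operatorname{sgn}\sin x$. Then $s(x)=\frac2\pi(\mathcal B(x)-\mathcal B(x+\pi))$, where $\mathcal B(x)=\sum_{j\ge1}j^{-1}\sin jx$. By Favard's theorem [5, Ch. 7, §4], there is $T\in\mathcal T_{k-1}$ with $(\mathcal B-T)\sin kx\ge0$.

For odd $k$, we therefore obtain $u_k\in\mathcal T_{k-1}$ with $(s-u_k)\sin kx\ge0$. Moreover,

$$
\|s-u_k\|_1=\int_{\mathbb T}s(x)s(kx)\,dx=2\pi/k.
$$

So the Fourier coefficients of $u_k$ of order at least $k/2$ are $O(1/k)$.

Put $K_l=\lceil\exp16^l\rceil$. Let $N_l>K_l^2$ be rapidly increasing powers of $3$, and define

$$
f(x)=\sum_{l\ge1}4^{-l}s(N_lx).
$$

Let $T_l$ be obtained from $\sum_{i<l}4^{-i}u_{N_l/N_i}(N_ix)$ by deleting the terms of degree greater than $N_l-K_l$. If $N_l$ is large enough, the deleted part is uniformly smaller than $4^{-l}/6$. Then $\|T_l\|_1\lesssim1$, and almost everywhere

$$
(f-T_l)(x)\,s(N_lx)\ge4^{-l}\big(1-\tfrac13-\tfrac16\big)=4^{-l}/2.
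$$

For $1\le\nu\le K_l$, put $\xi=K_lx-2\pi\nu/K_l$ and

$$
S_{l,\nu}(x)=\sum_{1\le j\le K_l/3}\frac{\sin(N_lx-j\xi)}j=\sin N_lx\sum_j\frac{\cos j\xi}j-\cos N_lx\sum_j\frac{\sin j\xi}j.
$$

This polynomial has degree at most $N_l-K_l$. The cosine sum is at least $-1$, and the sine sum has modulus at most $2$. Hence $S_{l,\nu}(x)s(N_lx)\ge-3$.

Set $P_{N_l-\nu}=T_l-\frac174^{-l}S_{l,\nu}$. Then $\operatorname{sgn}(f-P_{N_l-\nu})=s(N_lx)$ almost everywhere, and this function is orthogonal to $\mathcal T_{N_l-1}$. Thus $P_{N_l-\nu}$ is a best $L_1$ approximant. For the remaining degrees, choose any best approximant.

For every $x$, there is $\nu$ with $\operatorname{dist}(\xi,2\pi\mathbb Z)\le\pi/K_l$. For this $\nu$,

$$
|S_{l,\nu}(x)|\ge\tfrac12|\sin N_lx|\log(K_l/3)-2.
$$

By the Borel–Cantelli lemma, for almost every $x$ and all large $l$ we have $|\sin N_lx|\ge2^{-l}$ and $|T_l(x)|\le l^2$. Therefore $\max_\nu|P_{N_l-\nu}(x)|\gtrsim2^l$. ∎

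**Remark 6.1.** Theorem 6.1 uses the non-uniqueness of best $L_1$ approximants, so it leaves open the case $p=1$ for continuous functions. The proof of Theorem 5.1 uses that $f$ is real, which makes $\mathcal S_n$ two-dimensional. It does not give strong type $(p,p)$.
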